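\documentclass[11pt]{article}

\usepackage[a4paper,left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\dz}{\,\mathrm{d}\zeta}
\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dive}{\operatorname{div}}

\begin{document}

\title{Finite Dimensional Attractors for\\ Parabolic Variational Inequalities}
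\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that dissipative variational inequalities with a nondegenerate parabolic part have global attractors of finite fractal dimension, and that the Lyapunov bound known for differentiable semigroups remains valid for them. The nonlinear term may be multivalued and of arbitrary growth: it enters only through a one-sided Lipschitz condition. The bound is optimal up to its fractional part. In particular, the Cahn--Hilliard equation with the double obstacle potential has a finite dimensional attractor in every space dimension, and for thin interfaces its dimension is determined within a factor smaller than $\e$. For planar Bingham fluids we obtain a bound of the same order as for the Navier--Stokes equations, uniformly in the yield stress. The proofs combine exponentially weighted energy estimates with the information carried by finitely many trajectories observed in Gaussian noise.
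\end{abstract}

\section{Introduction}
\label{S1}

We study the long time behavior of the evolution problem
\[
\mathrm{(P)}\qquad y'(t) + \cF(y(t)) \ni 0 \ \text{ for } t > 0,\qquad y(0) = y_0,
\]
in a Hilbert space $H$, where the multivalued operator $\cF$ satisfies
\begin{equation}
(\xi - \eta, y - z) \ge a(y-z,y-z)\quad \forall \xi \in \cF(y),\ \forall \eta \in \cF(z).
\label{E1.1}
\end{equation}
Here $a$ is a symmetric bilinear form with eigenvalues $\mu_1 \le \mu_2 \le \dots \to \infty$, finitely many of which may be negative. The precise assumptions are given in \S\ref{S1.1}. Two examples are the Cahn--Hilliard equation and the reaction-diffusion system
\begin{align}
&\frac{\partial u}{\partial t} = \Delta \psi,\qquad \psi \in -\gamma\Delta u + \partial F(u) - u,\label{E1.2}\\
&\frac{\partial y}{\partial t} - \mathsf{A}\Delta y + f(y) \ni g.\label{E1.3}
\end{align}
The function $F$ is convex, and $f - \Lambda_f\Id$ is a maximal monotone graph for some $\Lambda_f < 0$. If $F$ is the indicator function of $[-1,1]$, then \eqref{E1.2} is the double obstacle problem of Blowey and Elliott \cite{BE}.

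Our main result on (P), Theorem \ref{T4.1}, says that if there is a bounded absorbing set, then there is a global attractor $\cA$ and its fractal dimension satisfies
\begin{equation}
\dim\cA \le d_L := m + \frac{|\mu_1 + \dots + \mu_m|}{\mu_{m+1}},
\label{E1.4}
\end{equation}
where $m \ge 0$ is the largest integer with $\mu_1 + \dots + \mu_m \le 0$. This is the Lyapunov, or Kaplan--Yorke, dimension associated with $a$. No continuity, growth, or gradient structure is required of $\cF$. We deduce \eqref{E1.4} from a more general theorem in which the form may depend on the trajectory, and which therefore applies to fluids as well.

A dimension bound is the usual way to express that a dissipative system has finitely many asymptotic degrees of freedom. There are two classical routes to it. The first is volume contraction \cite{DO,CFT,Temam}. It leads to \eqref{E1.4}, see \cite{CI} for the fractal dimension, but it requires the semigroup to be differentiable on the attractor. The second uses squeezing or smoothing properties of the difference of two solutions \cite{EFNT,EMZ,MP}. It gives larger bounds, and in practice it requires an upper estimate of $f(y) - f(z)$ by $y - z$ in some norm. For a variational inequality neither requirement is met in general: the semigroup is only Lipschitz continuous, and $f(y) - f(z)$ contains the difference of two Lagrange multipliers.

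Let us describe the closest results known to us. Segatti and Zelik \cite{SZ} proved finite dimensionality for \eqref{E1.3} with scalar diffusion and an obstacle potential, when the constraint set is a simplex or a smooth bounded convex set. Their proof estimates the difference of the multipliers and relies on the second-order structure of the equation. Systems \eqref{E1.3} with a diffusion matrix and a smooth supercritical $f$ are treated in \cite{Zelik,KSZ}, where finite dimensionality is obtained under additional conditions that control $f'$ from above. For \eqref{E1.2}, finite dimensional attractors are known for singular potentials of logarithmic type, which are smooth in $(-1,1)$; see \cite{MZ} and the survey \cite{CMZ}. For planar Bingham fluids the attractor was constructed by Seregin \cite{Seregin}. As far as we know, it has been an open problem whether the fractal dimension is finite for the double obstacle Cahn--Hilliard equation, for \eqref{E1.3} with a general monotone graph, and for Bingham fluids. We answer these three questions in the affirmative, with explicit bounds. For Ladyzhenskaya's fluid model in three dimensions, finite dimensionality is known by the method of short trajectories \cite{MP,BEKP}. There we obtain the bound that volume contraction would give if the semigroup were known to be differentiable.

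Our one-sided condition on $f$ is as in the work of Casas and Kunisch \cite{CK} on optimal control with discount factors, which is not concerned with attractors. They test a semilinear equation with $\e^{-\lambda t}y$, where $\lambda > -2\Lambda_f$ and $\Lambda_f$ is a lower bound for $f'$. The resulting estimates for differences of states hold on the infinite horizon and depend on $f$ only through $\Lambda_f$ \cite[Lemmas 3.2 and 3.3]{CK}. They then use two different rates, so that a bound for one weight yields convergence for the other \cite[Lemma 2.1]{CK}. We use a growing weight $\e^{2\sigma t}$, which lies on the other side of the threshold. The weighted estimate is still independent of the size of the nonlinearity, but now it has a defect, which is an operator of finite trace $\Theta$. We show that the weighted trajectories gain information at a rate of at most $\Theta$. For every smaller rate $\hat\sigma < \sigma$ and large $T$, this yields a covering by about $\e^{\Theta T}$ balls whose radius has shrunk by the factor $\e^{-\hat\sigma T}$.

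The information in question is the mutual information of a Gaussian channel, and the facts about it in Section \ref{S2} are essentially known. Its derivative was expressed through the estimation error in \cite{GSV,PV}. Its monotonicity under contractions is the entropic Kneser--Poulsen theorem of Aishwarya and Li \cite{AL}. The interpolation of two configurations in a doubled space is used in \cite{BC}, and our lower bound is the cutoff rate inequality \cite{Gallager}. We include proofs in the form that we need. What we add is the use of this quantity in place of the volume element. Its derivative involves only \emph{pairs} of trajectories, with nonnegative coefficients, and \eqref{E1.1} is a statement about pairs.

The paper is organized in the following way. Section \ref{S2} contains the analysis of the information functional. In Section \ref{S3} we derive covering and dimension estimates from a weighted energy inequality. The bound \eqref{E1.4} and its optimality are proved in Section \ref{S4}. Equations \eqref{E1.2} and \eqref{E1.3} are the subject of Section \ref{S5}, and fluids that of Section \ref{S6}. The last section reviews the choice of the rates and the limits of the results.

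\subsection{Standing assumptions and notation}
\label{S1.1}

Throughout, $H$ is a real separable Hilbert space of infinite dimension with inner product $(\cdot,\cdot)$ and norm $\|\cdot\|$. The fractal dimension of a compact set $K \subset H$ is
\[
\dim K = \limsup_{\varepsilon \to 0}\frac{\log N_\varepsilon(K)}{\log(1/\varepsilon)},
\]
where $N_\varepsilon(K)$ is the least number of closed balls of radius $\varepsilon$ that cover $K$. An $\varepsilon$-net of $K$ is a subset of $K$ such that the closed balls of radius $\varepsilon$ around its points cover $K$. We write $s_+ = \max\{s,0\}$.

Semigroups $\{S(t)\}_{t \ge 0}$ act on a closed set $X \subset H$ and are assumed to be jointly continuous in $(t,y_0)$. A set is absorbing if it contains $S(t)K$ for every bounded $K \subset X$ and all sufficiently large $t$. The global attractor is the compact set $\cA$ with $S(t)\cA = \cA$ that attracts all bounded sets. If $\cB$ is compact, absorbing, and positively invariant, then the attractor exists and equals $\bigcap_{t \ge 0}S(t)\cB$. It contains $y(0)$ for every bounded trajectory $y:(-\infty,0] \to X$. See \cite[Chapter I]{Temam} for these facts.

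For (P) we assume that $V$ is a Hilbert space, densely and compactly embedded in $H$, and that $a$ is a continuous symmetric bilinear form on $V$ such that
\begin{equation}
a(w,w) + \omega\|w\|^2 \ge \alpha\|w\|_V^2\quad \forall w \in V
\label{E1.5}
\end{equation}
for some $\omega \ge 0$ and $\alpha > 0$. Thus $a(w,w) = \sum_k\mu_k(w,e_k)^2$ for an orthonormal basis $\{e_k\}_{k \ge 1}$ of $H$. We assume that $\cF + \omega\Id$ is maximal monotone in $H$, that $D(\cF) \subset V$, and that \eqref{E1.1} holds. By \cite[Theorem 3.17]{Brezis}, (P) generates a semigroup on $X = \overline{D(\cF)}$, and $S(t)$ is Lipschitz continuous with constant $\e^{\omega t}$. Trajectories starting in $D(\cF)$ are Lipschitz continuous on bounded intervals and satisfy (P) almost everywhere.

These assumptions cover variational inequalities. Let $\Phi:V \to [0,\infty]$ be proper, convex, and lower semicontinuous. For $y \in V$ with $\Phi(y) < \infty$ we set
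\begin{equation}
\cF_\Phi(y) = \{\xi \in H : (\xi,v - y) \le a(y,v - y) + \Phi(v) - \Phi(y)\ \ \forall v \in V\}.
\label{E1.6}
\end{equation}
Then $\cF_\Phi + \omega\Id$ is the subdifferential of $\frac12a(y,y) + \frac{\omega}{2}\|y\|^2 + \Phi(y)$, extended by $+\infty$ outside $V$. By \eqref{E1.5} this functional is convex and lower semicontinuous on $H$, so that $\cF_\Phi + \omega\Id$ is maximal monotone. Adding the inequalities \eqref{E1.6} for $y$ and $z$, with $v = z$ and $v = y$ respectively, we get \eqref{E1.1}.

\section{Analysis of the information functional}
\label{S2}

Let $x = (x_1,\dots,x_M) \in H^M$. We choose a subspace $E \subset H$ of finite dimension $\ell$ containing these points and define, for $\zeta \in E$,
\[
G_i(\zeta) = (2\pi)^{-\frac{\ell}{2}}\e^{-\frac12\|\zeta - x_i\|^2},\qquad G = \frac1M\sum_{i = 1}^MG_i,\qquad p_i = \frac{G_i}{MG}.
\]
For each $\zeta$ the numbers $p_i(\zeta)$ form a probability vector. We set
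\begin{equation}
\cI(x) = \frac1M\sum_{i = 1}^M\int_EG_i\log\frac{G_i}{G}\dz,\qquad \pi_{ij}(x) = \int_Ep_ip_jG\dz.
\label{E2.1}
\end{equation}
The number $\cI(x)$ is the mutual information between a uniformly distributed index $i$ and the observation of $x_i$ in standard Gaussian noise. From the definition we have
\begin{equation}
\pi_{ij} = \pi_{ji} \ge 0\quad\text{and}\quad \sum_{j = 1}^M\pi_{ij} = \frac1M.
\label{E2.2}
\end{equation}

If $E$ is enlarged, every $G_i$ is multiplied by the same Gaussian density in the new variables. Hence $\cI$ and $\pi_{ij}$ do not depend on $E$. They are also invariant under rigid motions. Consequently they are functions of the matrix $d = (\|x_i - x_j\|^2)_{i,j}$ alone, and we also write $\cI(d)$ and $\pi_{ij}(d)$.

The set $\mathcal D$ of all such matrices is closed, and $\cI$ and $\pi_{ij}$ are continuous on it. Indeed, let $d^k \in \mathcal D$ converge to $d$. We realize $d^k$ by points of $\R^M$ with $x_1^k = 0$. These configurations are bounded, so that every subsequence has a further subsequence converging to a realization of $d$. Along it we can pass to the limit in \eqref{E2.1} by dominated convergence.

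\begin{lemma}
For every $x \in H^M$ the following inequalities hold.

\noindent i) For every $b \in H$ we have $\cI(x) \le \frac{1}{2M}\sum_i\|x_i - b\|^2$.

\noindent ii) We have $\e^{-\cI(x)} \le \frac{1}{M^2}\sum_{i,j}\e^{-\frac18\|x_i - x_j\|^2}$.

\noindent iii) For every nonnegative self-adjoint operator $B$ of finite trace on $H$,
\begin{equation}
\frac12\sum_{i,j}\pi_{ij}(x)\big(B(x_i - x_j),x_i - x_j\big) \le \tr B.
\label{E2.3}
\end{equation}
\label{L2.1}
\end{lemma}

\begin{proof}
i) We take $E$ containing $b$ and denote by $G_b$ the standard Gaussian density centered at $b$. Then
\[
\cI(x) = \frac1M\sum_i\int_EG_i\log\frac{G_i}{G_b}\dz - \int_EG\log\frac{G}{G_b}\dz.
\]
The $i$-th integral in the sum equals $\frac12\|x_i - b\|^2$. The last integral is nonnegative by Jensen's inequality.

ii) Let $h = \frac1M\sum_i\sqrt{G_i}$ and $\tilde p_i = \sqrt{G_i}/(Mh)$. Since $(\tilde p_i)$ is a probability vector, we have $\sum_ip_i\log p_i \ge \sum_ip_i\log\tilde p_i$. Using this and Jensen's inequality we obtain
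\begin{align*}
\cI(x) &= \int_E\sum_ip_i\log(Mp_i)\,G\dz \ge -\frac1M\sum_i\int_EG_i\log\frac{h}{\sqrt{G_i}}\dz\\
&\ge -\log\Big(\frac1M\sum_i\int_E\sqrt{G_i}\,h\dz\Big) = -\log\Big(\frac{1}{M^2}\sum_{i,j}\int_E\sqrt{G_iG_j}\dz\Big).
\end{align*}
It remains to note that $\int_E\sqrt{G_iG_j}\dz = \e^{-\frac18\|x_i - x_j\|^2}$.

iii) By the spectral theorem it suffices to consider $B = (\cdot,v)v$ with $\|v\| = 1$. We take $E$ containing $v$. The variance of a random variable does not exceed its mean square distance to any constant. Therefore, for every $\zeta \in E$,
\[
\frac12\sum_{i,j}p_i(\zeta)p_j(\zeta)(x_i - x_j,v)^2 \le \sum_ip_i(\zeta)(x_i - \zeta,v)^2.
\]
We multiply by $G(\zeta)$ and integrate. The right hand side becomes
\[
\frac1M\sum_i\int_E(x_i - \zeta,v)^2G_i\dz = 1 = \tr B.\qedhere
\]
\end{proof}

The next lemma takes the place of Liouville's formula for volumes. The curves are only assumed to be continuous.

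\begin{lemma}
Let $x_1,\dots,x_M \in C([0,T];H)$ and $d_{ij}(t) = \|x_i(t) - x_j(t)\|^2$. Assume that there are functions $h_{ij} \in L^1(0,T)$ such that
\begin{equation}
d_{ij}(t_2) - d_{ij}(t_1) \le \int_{t_1}^{t_2}h_{ij}(t)\dt\quad \text{for } 0 \le t_1 \le t_2 \le T.
\label{E2.4}
\end{equation}
Then we have
\begin{equation}
\cI(x(T)) \le \cI(x(0)) + \frac14\int_0^T\sum_{i,j}\pi_{ij}(x(t))h_{ij}(t)\dt.
\label{E2.5}
\end{equation}
\label{L2.2}
\end{lemma}

\begin{proof}
The proof has three steps.\vspace{2mm}

{\em Step I: Smooth curves in finite dimension.} Let $\theta \mapsto x_i(\theta)$ be $C^1$ curves in a Euclidean space $E$ of dimension $\ell$, with derivatives $\dot x_i$. We claim that
\begin{equation}
\frac{d}{d\theta}\cI(x(\theta)) = \frac14\sum_{i,j}\pi_{ij}(x(\theta))\frac{d}{d\theta}\|x_i(\theta) - x_j(\theta)\|^2.
\label{E2.6}
\end{equation}
We have $\cI = -\int_EG\log G\dz - \frac{\ell}{2}\log(2\pi\e)$. Since $\partial_\theta G_i = -(\dot x_i,\nabla G_i)$, we also have $\partial_\theta G = -\dive(Gv)$ with $v = \sum_ip_i\dot x_i$. Locally uniformly in $\theta$, the function $G$ and its first derivatives have Gaussian decay, $|\log G| \le C(1 + \|\zeta\|^2)$, and $v$ and $\nabla v$ are bounded. Thus we may differentiate under the integral and integrate by parts:
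\[
\frac{d\cI}{d\theta} = \int_E\dive(Gv)\log G\dz = -\int_E(v,\nabla G)\dz = \int_EG\dive v\dz.
\]
A direct computation gives $\nabla p_i = p_i\sum_jp_j(x_i - x_j)$. Hence
\[
\dive v = \sum_{i,j}p_ip_j(\dot x_i,x_i - x_j) = \frac12\sum_{i,j}p_ip_j(\dot x_i - \dot x_j,x_i - x_j),
\]
which proves \eqref{E2.6}.\vspace{2mm}

{\em Step II: Two configurations.} Let $d^0, d^1 \in \mathcal D$ be realized by points $x^0_i, x^1_i \in \R^M$. For $\theta \in [0,1]$ the points $x_i(\theta) = (\sqrt{1 - \theta}\,x_i^0,\sqrt{\theta}\,x_i^1) \in \R^{2M}$ realize the matrix $(1 - \theta)d^0 + \theta d^1$. In particular, $\mathcal D$ is convex. We apply \eqref{E2.6} on $(0,1)$ and use the continuity of $\cI$ at the endpoints to get
\begin{equation}
\cI(d^1) - \cI(d^0) = \frac14\sum_{i,j}(d^1_{ij} - d^0_{ij})\int_0^1\pi_{ij}\big((1 - \theta)d^0 + \theta d^1\big)\,\mathrm{d}\theta.
\label{E2.7}
\end{equation}

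{\em Step III: Passage to the limit.} For an integer $J \ge 1$ let $s_k = kT/J$. For $t \in [s_k,s_{k+1})$ we set
\[
\pi^J_{ij}(t) = \int_0^1\pi_{ij}\big((1 - \theta)d(s_k) + \theta d(s_{k+1})\big)\,\mathrm{d}\theta.
\]
These step functions are nonnegative. We apply \eqref{E2.7} and \eqref{E2.4} on each subinterval and sum over $k$, which gives
\[
\cI(x(T)) - \cI(x(0)) \le \frac14\int_0^T\sum_{i,j}\pi_{ij}^J(t)h_{ij}(t)\dt.
\]
The function $d$ is continuous on $[0,T]$ and $\pi_{ij}$ is uniformly continuous on bounded subsets of $\mathcal D$. Hence $\pi^J_{ij}(t) \to \pi_{ij}(x(t))$ uniformly as $J \to \infty$, and \eqref{E2.5} follows.
\end{proof}

\section{Weighted energy inequalities and dimension estimates}
\label{S3}

In this section no equation is involved. We only use an exponentially weighted inequality for the difference of two trajectories. The remainder $r_y$ below is zero for (P) and will be needed in Section \ref{S6}.

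\begin{theorem}
Let $\sigma, T, \varepsilon > 0$ and $\kappa \ge 2$. Let $\cY \subset C([0,T];H)$ be a nonempty family whose initial values lie in a closed ball of radius $\varepsilon$. Let $\{B(t)\}_{t \in (0,T)}$ be a weakly measurable family of nonnegative self-adjoint operators on $H$ with
\begin{equation}
\int_0^T\tr B(t)\dt \le \kappa - 2.
\label{E3.1}
\end{equation}
Assume that for every $y \in \cY$ there is a function $r_y \ge 0$ with $\int_0^Tr_y\dt \le 1$ such that, for all $z \in \cY$ and $0 \le t_1 \le t_2 \le T$, the difference $w = y - z$ satisfies
\begin{equation}
\frac{\e^{2\sigma t_2}}{2}\|w(t_2)\|^2 - \frac{\e^{2\sigma t_1}}{2}\|w(t_1)\|^2 \le \int_{t_1}^{t_2}\Big[\e^{2\sigma t}\big(B(t)w(t),w(t)\big) + \varepsilon^2r_y(t)\Big]\dt.
\label{E3.2}
\end{equation}
Then the set $\{y(T) : y \in \cY\}$ has a $\sqrt{8\kappa}\,\e^{-\sigma T}\varepsilon$-net with at most $\e^\kappa$ elements.
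\label{T3.1}
\end{theorem}

\begin{proof}
Let $y_1,\dots,y_M \in \cY$ satisfy
\begin{equation}
\|y_i(T) - y_j(T)\| > \sqrt{8\kappa}\,\e^{-\sigma T}\varepsilon\quad\text{for } i \ne j.
\label{E3.3}
\end{equation}
We introduce the weighted trajectories $x_i(t) = \varepsilon^{-1}\e^{\sigma t}y_i(t)$. By \eqref{E3.2} they satisfy \eqref{E2.4} with
\[
h_{ij} = 2\big(B(x_i - x_j),x_i - x_j\big) + 2r_{y_i}.
\]
These functions are integrable because $\|B(t)\| \le \tr B(t)$. The points $x_i(0)$ lie in a ball of radius $1$, so that $\cI(x(0)) \le \frac12$ by Lemma \ref{L2.1}-i). Now \eqref{E2.5}, \eqref{E2.3}, and \eqref{E2.2} yield
\[
\cI(x(T)) \le \frac12 + \int_0^T\tr B(t)\dt + \frac{1}{2M}\sum_{i = 1}^M\int_0^Tr_{y_i}\dt \le \kappa - 1.
\]
On the other hand, \eqref{E3.3} means that $\|x_i(T) - x_j(T)\|^2 > 8\kappa$ for $i \ne j$. With Lemma \ref{L2.1}-ii) we infer
\[
\e^{1 - \kappa} \le \e^{-\cI(x(T))} \le \frac1M + \e^{-\kappa}.
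\]
Therefore $M \le \e^\kappa/(\e - 1) \le \e^\kappa$. Hence there is a family of largest cardinality satisfying \eqref{E3.3}, and its values at time $T$ form the required net.
\end{proof}

We now iterate this estimate. The factor $\sqrt{8\kappa}$ grows with $T$, and it is absorbed by passing from $\sigma$ to a smaller rate $\hat\sigma$.

\begin{theorem}
Let $\cB$ be a nonempty, compact, positively invariant set of a semigroup, and let $\cA = \bigcap_{t \ge 0}S(t)\cB$. Let $\sigma, \Theta > 0$ and $C_0 \ge 2$. Assume that for every $T > 0$ there is $\varepsilon_T > 0$ with the following property: for all $\bar y_0 \in \cB$ and $\varepsilon \in (0,\varepsilon_T]$, the family
\[
\cY = \{S(\cdot)y_0 : y_0 \in \cB,\ \|y_0 - \bar y_0\| \le \varepsilon\}
\]
satisfies the assumptions of Theorem \ref{T3.1} with $\kappa = \Theta T + C_0$, where the operators $B(t)$ may depend on the family. Then
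\begin{equation}
\dim\cA \le \frac{\Theta}{\sigma}.
\label{E3.4}
\end{equation}
Moreover, for every $\hat\sigma \in (0,\sigma)$ there are $T, C > 0$ and a compact set $\cM$ such that $\cA \subset \cM \subset \cB$, $S(T)\cM \subset \cM$, and
\begin{equation}
\dim\cM \le \frac{\Theta}{\hat\sigma},\qquad \sup_{y_0 \in \cB}\operatorname{dist}(S(t)y_0,\cM) \le C\e^{-\hat\sigma t}\quad \forall t \ge 0.
\label{E3.5}
\end{equation}
\label{T3.2}
\end{theorem}

\begin{proof}
It is enough to construct $\cM$, because \eqref{E3.4} then follows by letting $\hat\sigma \to \sigma$. Once Theorem \ref{T3.1} is available, the construction is the standard one for exponential attractors \cite{EFNT,EMZ}.\vspace{2mm}

{\em Step I: Choice of $T$.} Let $\kappa = \Theta T + C_0$ and $\rho = \sqrt{8\kappa}\,\e^{-\sigma T}$. As $T \to \infty$ we have $\kappa/T \to \Theta$ and $\frac1T\log\frac1\rho \to \sigma > \hat\sigma$. We fix $T$ so large that
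\begin{equation}
\rho \le \e^{-\hat\sigma T}\quad\text{and}\quad \frac{\kappa}{\log(1/\rho)} \le \frac{\Theta}{\hat\sigma}.
\label{E3.6}
\end{equation}
We set $\delta_k = \rho^k\varepsilon_T$ and $\cB_k = S(kT)\cB$. These sets are compact and decrease to $\cA$.\vspace{2mm}

{\em Step II: Construction of nets.} Let $E_0$ be a finite $\delta_0$-net of $\cB$, with $N_0$ elements. Suppose that $E_k$ is a $\delta_k$-net of $\cB_k$. The assumptions of Theorem \ref{T3.1} pass to subfamilies. For each $\bar y_0 \in E_k$ we apply that theorem to the trajectories starting in $\{y_0 \in \cB_k : \|y_0 - \bar y_0\| \le \delta_k\}$. The union of the resulting nets is a $\delta_{k+1}$-net $E_{k+1}$ of $\cB_{k+1}$. By induction, $E_k$ has at most $N_0\e^{k\kappa}$ elements.\vspace{2mm}

{\em Step III: The set $\cM$.} We define
\[
Z_k = \bigcup_{j = 0}^kS((k - j)T)E_j \subset \cB_k,\qquad \cM = \cA \cup \bigcup_{k \ge 0}Z_k = \bigcap_{k \ge 0}\big(Z_0 \cup \dots \cup Z_k \cup \cB_k\big).
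\]
The last expression shows that $\cM$ is compact. From $S(T)Z_k \subset Z_{k+1}$ we get $S(T)\cM \subset \cM$. Since $E_k \subset Z_k$, the set $Z_0 \cup \dots \cup Z_k$ is a $\delta_k$-net of $\cM$. It has at most $(k + 1)^2N_0\e^{k\kappa}$ elements, and hence $\dim\cM \le \kappa/\log(1/\rho)$. Finally, for $t \in [kT,(k+1)T]$ the set $S(t)\cB \subset \cB_k$ lies within distance $\delta_k$ of $E_k \subset \cM$. Together with \eqref{E3.6}, this proves \eqref{E3.5}.
\end{proof}

\begin{remark}
If $(t,y_0) \mapsto S(t)y_0$ is Lipschitz continuous on $[0,T] \times \cB$, then $\bigcup_{0 \le t \le T}S(t)\cM$ is positively invariant for all times. It is then an exponential attractor in the sense of \cite{EFNT}, of dimension at most $1 + \Theta/\hat\sigma$.
\label{R3.1}
\end{remark}

The set $\cB$ will be provided by the following elementary lemma.

\begin{lemma}
Let $\cB_0 \subset X$ be a bounded absorbing set of a semigroup. Assume that there is a compact set $K \subset H$ which every trajectory starting in $\cB_0$ meets at some time in $[0,1]$. Then there is a compact, absorbing, positively invariant set $\cB \subset \overline{S(1)\cB_0}$.
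\label{L3.1}
\end{lemma}

\begin{proof}
The set $S(1)\cB_0$ is contained in $\{S(t)v : t \in [0,1],\ v \in K \cap X\}$, which is compact by joint continuity. Let $t_0$ be such that $S(t)\cB_0 \subset \cB_0$ for $t \ge t_0$. Then the closure of $\bigcup_{t \ge t_0 + 1}S(t)\cB_0$ has the stated properties.
\end{proof}

\section{Existence of an attractor for (P) and the Lyapunov bound}
\label{S4}

We return to (P), under the assumptions of \S\ref{S1.1}. For $\sigma > 0$ we define the operator of finite rank
\[
B_\sigma w = \sum_{k \ge 1}(\sigma - \mu_k)_+(w,e_k)e_k,\qquad \Theta(\sigma) = \tr B_\sigma = \sum_{k \ge 1}(\sigma - \mu_k)_+.
\]

\begin{theorem}
Assume that the semigroup generated by {\rm (P)} has a bounded absorbing set. Then it has a compact, absorbing, positively invariant set $\cB$, and Theorem \ref{T3.2} applies for every $\sigma > 0$ and every positive $\Theta \ge \Theta(\sigma)$. In particular, the global attractor exists and
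\begin{equation}
\dim\cA \le \inf_{\sigma > 0}\frac{\Theta(\sigma)}{\sigma} \le d_L.
\label{E4.1}
\end{equation}
\label{T4.1}
\end{theorem}

\begin{proof}
{\em Step I: Two weighted estimates.} Let $y$ and $z$ be trajectories starting in $D(\cF)$ and let $w = y - z$. From \eqref{E1.1} we get
\[
\frac12\frac{d}{dt}\|w\|^2 + a(w,w) \le 0\quad\text{for almost all } t > 0.
\]
First we multiply by the discount factor $\e^{-2\omega t}$. With \eqref{E1.5} this gives
\begin{equation}
\alpha\int_0^\infty\e^{-2\omega t}\|w(t)\|_V^2\dt \le \frac12\|w(0)\|^2.
\label{E4.2}
\end{equation}
Next we multiply by $\e^{2\sigma t}$ and obtain
\[
\frac12\frac{d}{dt}\big(\e^{2\sigma t}\|w\|^2\big) \le \e^{2\sigma t}\sum_{k \ge 1}(\sigma - \mu_k)(w,e_k)^2 \le \e^{2\sigma t}(B_\sigma w,w).
\]
After integration this is \eqref{E3.2} with $B(t) = B_\sigma$ and $r_y = 0$. Every trajectory in $X$ is a locally uniform limit of trajectories starting in $D(\cF)$. Hence \eqref{E3.2} holds for all trajectories, and so does \eqref{E4.2} by weak lower semicontinuity.\vspace{2mm}

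{\em Step II: Compactness.} Let $\cB_0$ be a bounded absorbing set and fix one trajectory $z$. By \eqref{E4.2} there is $R > 0$ such that every trajectory $y$ starting in $\cB_0$ satisfies $\|y(t) - z(t)\|_V \le R$ for some $t \in [0,1]$. The set $K = z([0,1]) + \{v \in V : \|v\|_V \le R\}$ is compact in $H$. Thus Lemma \ref{L3.1} provides $\cB$.\vspace{2mm}

{\em Step III: The dimension.} By Step I, the assumptions of Theorem \ref{T3.2} hold with $C_0 = 2$ and any $\varepsilon_T$. This gives the first inequality in \eqref{E4.1}. By the definition of $m$ we have $\mu_{m+1} > |\mu_1 + \dots + \mu_m|$. For $\sigma = \mu_{m+1}$ we find
\[
\frac{\Theta(\sigma)}{\sigma} = \frac{1}{\mu_{m+1}}\sum_{k = 1}^m(\mu_{m+1} - \mu_k) = d_L.\qedhere
\]
\end{proof}

\begin{remark}
By \eqref{E4.2}, the mapping $y_0 \mapsto S(\cdot)y_0$ is Lipschitz continuous for the discounted distance $(\int_0^\infty\e^{-\lambda t}\|y - z\|_V^2\dt)^{1/2}$ used in \cite{CK}, for every $\lambda \ge 2\omega$. Hence the set of trajectories on $\cA$ also has dimension at most $d_L$ for this distance.
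\end{remark}

We have $m \le d_L < m + 1$. The next theorem shows, for every form $a$ for which $d_L$ is not an integer, that the integer part of the bound is attained.

\begin{theorem}
Assume that $\mu_1 + \dots + \mu_m < 0$. Then there is an operator $\cF$ satisfying the assumptions of \S\ref{S1.1} for which $X$ is bounded and $\dim\cA \ge m$.
\label{T4.2}
\end{theorem}

\begin{proof}
Let $E$ be the span of $e_1,\dots,e_m$, let $A$ be the operator on $E$ with $Ae_k = \mu_ke_k$, and set $c = \frac1m\tr A < 0$. There is an orthonormal basis $v_1,\dots,v_m$ of $E$ with $a(v_i,v_i) = c$ for all $i$. Indeed, $c$ lies between the extreme eigenvalues, so that the intermediate value theorem provides $v_1$. The restriction of $a$ to the orthogonal complement of $v_1$ in $E$ has trace $(m - 1)c$, and we continue by induction.

Let $J$ be the skew-adjoint operator on $H$ that vanishes on $E^\perp$ and satisfies $(Jv_j,v_i) = -a(v_j,v_i)$ for $i > j$. The matrix of $A + J$ in the basis $\{v_i\}$ is triangular with all diagonal entries equal to $c$. Therefore $\e^{-t(A + J)} \to 0$ on $E$ as $t \to -\infty$.

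We take for $\Phi$ the indicator function of $\{v \in V : \|v\| \le 1\}$ and set $\cF = \cF_\Phi + J$. Since $J$ is bounded and skew-adjoint, $\cF$ satisfies the assumptions of \S\ref{S1.1}, and $X$ is the closed unit ball of $H$. For $y \in E$ with $\|y\| \le 1$, \eqref{E1.6} shows that $(A + J)y \in \cF(y)$. Consequently, for all sufficiently small $y_0 \in E$, the function $\e^{-t(A + J)}y_0$ is a bounded trajectory on $(-\infty,0]$. Thus $\cA$ contains a ball of $E$.
\end{proof}

\section{Phase separation and reaction-diffusion systems}
\label{S5}

In this section we apply Theorem \ref{T4.1} to \eqref{E1.2} and \eqref{E1.3}. The unknown takes values in $\R^N$ and is defined on a bounded domain $\Omega \subset \R^n$. The integers $n, N \ge 1$ are arbitrary. We denote by $c_n$ the volume of the unit ball of $\R^n$ divided by $(2\pi)^n$.

\subsection{Case I: The Cahn--Hilliard equation}
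\label{S5.1}

Let $\Omega$ have a Lipschitz boundary and let $\gamma > 0$. Let $F:\R^N \to [0,\infty]$ be convex and lower semicontinuous with bounded effective domain. We impose homogeneous Neumann conditions on $u$ and $\psi$ in \eqref{E1.2}, and we fix the conserved mean value $\bar u$ in the interior of the effective domain of $F$. This includes the double obstacle potential, its multicomponent version on a simplex, and the logarithmic potentials.

We use the usual formulation as a variational inequality for $y = u - \bar u$; see \cite{BE}. Let $V$ be the space of functions in $H^1(\Omega)^N$ with zero mean, with norm $\|\nabla v\|_{L^2}$. Let $H = V^*$, in which $V$ is embedded through the $L^2$ product. We set
\[
a(v,w) = \int_\Omega(\gamma\nabla v:\nabla w - v\cdot w)\dx,\qquad \Phi(v) = \int_\Omega F(\bar u + v)\dx.
\]
Then \eqref{E1.2} is problem (P) with $\cF = \cF_\Phi$. The inequality
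\begin{equation}
\|v\|_{L^2}^2 \le \|v\|_H\|\nabla v\|_{L^2}\quad \forall v \in V
\label{E5.1}
\end{equation}
gives \eqref{E1.5} with $\omega = \frac{1}{2\gamma}$ and $\alpha = \frac{\gamma}{2}$.

Let $0 < \lambda_1 \le \lambda_2 \le \dots$ be the eigenvalues of the Neumann Laplacian on $V$, with eigenfunctions $\phi_k$. We denote by $\cN(\Lambda)$ the number of indices $k$ with $\lambda_k < \Lambda$. On a Lipschitz domain the $\phi_k$ are bounded, and Weyl's law $\cN(\Lambda) \sim Nc_n|\Omega|\Lambda^{n/2}$ holds as $\Lambda \to \infty$; see \cite{FLW} for the latter.

\begin{theorem}
Equation \eqref{E1.2} has a global attractor $\cA_\gamma \subset H$, and
\begin{equation}
\dim\cA_\gamma \le \frac98\,\cN\Big(\frac2\gamma\Big),\qquad \limsup_{\gamma \to 0}\frac{\dim\cA_\gamma}{\cN(1/\gamma)} \le \Big(\frac{n + 4}{n + 2}\Big)^{\frac n2} < \e.
\label{E5.2}
\end{equation}
If $F$ vanishes in a neighborhood of $\bar u$, as it does for obstacle potentials, then
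\begin{equation}
\dim\cA_\gamma \ge \cN\Big(\frac1\gamma\Big).
\label{E5.3}
\end{equation}
\label{T5.1}
\end{theorem}

\begin{proof}
The set $X$ is bounded because the effective domain of $F$ is bounded. Hence Theorem \ref{T4.1} applies. The eigenvalues of $a$ with respect to $H$ are, up to their order, the numbers $\lambda_k(\gamma\lambda_k - 1)$. Given $\Lambda > 1/\gamma$ we choose $\sigma = \Lambda(\gamma\Lambda - 1) > 0$. Then $\lambda_k(\gamma\lambda_k - 1) < \sigma$ if and only if $\lambda_k < \Lambda$, and \eqref{E4.1} gives
\begin{equation}
\dim\cA_\gamma \le \cN(\Lambda) + \frac1\sigma\sum_{\lambda_k < \Lambda}(\lambda_k - \gamma\lambda_k^2).
\label{E5.4}
\end{equation}
For $\Lambda = 2/\gamma$ we have $\sigma = 2/\gamma$, and each term of the sum is at most $\frac{1}{4\gamma}$. This proves the first estimate in \eqref{E5.2}.

Now let $\gamma\Lambda = \frac{n + 4}{n + 2}$, so that $\sigma = \frac{2\Lambda}{n + 2}$. By Weyl's law and integration by parts,
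\[
\sum_{\lambda_k < \Lambda}\lambda_k^j = \Big(\frac{n}{n + 2j} + o(1)\Big)\Lambda^j\cN(\Lambda)\quad\text{as } \gamma \to 0,\qquad j = 1, 2.
\]
With this choice of $\Lambda$ the leading terms of the sum in \eqref{E5.4} cancel. Thus $\dim\cA_\gamma \le (1 + o(1))\cN(\Lambda)$, and Weyl's law yields the second estimate in \eqref{E5.2}.

To prove \eqref{E5.3} we consider
\[
y(t) = \sum_{\lambda_k < 1/\gamma}b_k\e^{\lambda_k(1 - \gamma\lambda_k)t}\phi_k,\qquad t \le 0.
\]
It satisfies $(y',v) + a(y,v) = 0$ for all $v \in V$. If the coefficients $b_k$ are small enough, then $\Phi(y(t)) = 0 \le \Phi(v)$ for all $t \le 0$ and $v \in V$. By \eqref{E1.6}, $y$ is a bounded trajectory on $(-\infty,0]$. Hence $\cA_\gamma$ contains a ball of a subspace of dimension $\cN(1/\gamma)$.
\end{proof}

\begin{remark}
We apply the regularizing effect of subdifferential flows \cite[Theorem 3.6]{Brezis}, with $\omega y$ as right hand side. It shows that $\|y(1)\|_V$ and $\|y'\|_{L^2(1/2,1;H)}$ are bounded uniformly for $y_0 \in X$. By the first bound and \eqref{E5.1}, the dimension of $\cA_\gamma$ in $L^2(\Omega)^N$ lies between $\dim\cA_\gamma$ and $2\dim\cA_\gamma$. By the second bound and the Lipschitz continuity of $S(t)$, the derivatives $y'$ are uniformly bounded in $H$ on $[1,T + 1]$. Hence Remark \ref{R3.1} applies, and \eqref{E1.2} has exponential attractors.
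\end{remark}

\subsection{Case II: Systems with an arbitrary monotone graph}
\label{S5.2}

We consider \eqref{E1.3} with homogeneous Dirichlet conditions and $g \in L^2(\Omega)^N$. No regularity of the boundary is needed. The constant matrix $\mathsf A \in \R^{N \times N}$ need not be symmetric. We assume that there are $\nu > 0$, $\Lambda_f < 0$, and $C_f \ge 0$ such that
\begin{align}
&\mathsf As\cdot s \ge \nu|s|^2\quad \forall s \in \R^N,\label{E5.5}\\
&\beta := f - \Lambda_f\Id \text{ is maximal monotone in } \R^N \text{ and } 0 \in f(0),\label{E5.6}\\
&\xi\cdot s \ge -C_f\quad \forall s \in D(f),\ \forall \xi \in f(s).\label{E5.7}
\end{align}
Condition \eqref{E5.6} holds for every $C^1$ function with $f(0) = 0$ and $f' \ge \Lambda_f$ in the sense of quadratic forms, whatever its growth. Conditions \eqref{E5.6} and \eqref{E5.7} both hold if $\beta$ is the normal cone of any compact convex set containing $0$.

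\begin{theorem}
Under the assumptions \eqref{E5.5}--\eqref{E5.7}, system \eqref{E1.3} has a global attractor $\cA \subset L^2(\Omega)^N$, and
\begin{equation}
\dim\cA \le Nc_n|\Omega|\Big(\frac{(n + 2)|\Lambda_f|}{n\nu}\Big)^{\frac n2}.
\label{E5.8}
\end{equation}
\label{T5.2}
\end{theorem}

\begin{proof}
We take $H = L^2(\Omega)^N$, $V = H_0^1(\Omega)^N$, $\omega = -\Lambda_f$, and
\[
a(v,w) = \int_\Omega(\nu\nabla v:\nabla w + \Lambda_fv\cdot w)\dx.
\]
For $y \in V$ with $\Delta y \in H$, let $\cF(y)$ consist of the functions $-\mathsf A\Delta y + \xi - g$, where $\xi \in H$ and $\xi \in f(y)$ almost everywhere. Then \eqref{E1.1} and \eqref{E1.5} hold.

Let us check that $\cF + \omega\Id = -\mathsf A\Delta + \beta - g$ is maximal monotone. The operator $-\mathsf A\Delta$ is maximal monotone by the Lax--Milgram theorem. Let $\beta_\delta$ be the Yosida approximation of $\beta$. Given $h \in H$, let $y_\delta$ solve
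\[
y_\delta - \mathsf A\Delta y_\delta + \beta_\delta(y_\delta) = h.
\]
By \cite[Theorem 2.4]{Brezis}, $h$ belongs to the range of $\Id - \mathsf A\Delta + \beta$ if $\beta_\delta(y_\delta)$ stays bounded in $H$ as $\delta \to 0$. The function $\beta_\delta$ is Lipschitz continuous and monotone, and $\beta_\delta(0) = 0$. Hence $\beta_\delta(y_\delta) \in V$, and difference quotients show that $\int_\Omega\nabla\beta_\delta(y_\delta):\nabla y_\delta\dx \ge 0$. Testing with $y_\delta$ and with $-\Delta y_\delta$ we get $\|y_\delta\| \le \|h\|$ and $\nu\|\Delta y_\delta\| \le \|h\|$. The equation now gives the bound for $\beta_\delta(y_\delta)$.

By \eqref{E5.7}, the trajectories starting in $D(\cF)$ satisfy
\[
\frac12\frac{d}{dt}\|y\|^2 + \nu\|\nabla y\|_{L^2}^2 \le C_f|\Omega| + (g,y).
\]
The inequalities of Poincar\'e and Gronwall, together with the density of $D(\cF)$ in $X$, yield a bounded absorbing set. Thus Theorem \ref{T4.1} applies.

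The eigenvalues of $a$ are $\nu\lambda_k + \Lambda_f$, each repeated $N$ times, where $\lambda_k$ now denotes the eigenvalues of the scalar Dirichlet Laplacian. The Berezin--Li--Yau inequality \cite{FLW} states that
\[
\sum_{k \ge 1}(\Lambda - \lambda_k)_+ \le \frac{2}{n + 2}c_n|\Omega|\Lambda^{1 + \frac n2}\quad \forall \Lambda > 0.
\]
We choose $\sigma = \frac2n|\Lambda_f|$ and $\Lambda = (\sigma + |\Lambda_f|)/\nu$, so that $\frac{2\nu\Lambda}{n + 2} = \sigma$. Then
\[
\Theta(\sigma) = N\nu\sum_{k \ge 1}(\Lambda - \lambda_k)_+ \le \sigma Nc_n|\Omega|\Lambda^{\frac n2},
\]
and \eqref{E5.8} follows from \eqref{E4.1}.
\end{proof}

\section{Non-Newtonian fluids}
\label{S6}

In the presence of convection, the form in the energy inequality depends on the solution, and we use Theorem \ref{T3.2} directly. Let $\Omega \subset \R^n$ be a smooth bounded domain. We denote by $H$ and $V_p$ the closures of the divergence free fields of $C_c^\infty(\Omega)^n$ in $L^2(\Omega)^n$ and in $W^{1,p}(\Omega)^n$. Further, $Dv$ is the symmetric part of $\nabla v$ and $b(u,v,w) = \int_\Omega(u\cdot\nabla)v\cdot w\dx$. Given $\nu > 0$ and $g \in H \setminus \{0\}$ we consider
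\begin{equation}
\langle y',v - y\rangle + \nu\int_\Omega\nabla y:\nabla(v - y)\dx + b(y,y,v - y) + j(v) - j(y) \ge (g,v - y)
\label{E6.1}
\end{equation}
for all $v \in V_p$ and almost all $t > 0$. We treat two models, both with a parameter $\tau > 0$:
\begin{align}
&n = 2,\quad p = 2,\quad j(v) = \tau\int_\Omega|Dv|\dx,\label{E6.2}\\
&n = 3,\quad p \ge \frac52,\quad j(v) = \frac{\tau}{p}\int_\Omega|Dv|^p\dx.\label{E6.3}
\end{align}
The first is the Bingham fluid with yield stress $\tau$. The second is Ladyzhenskaya's model, which for $p = 3$ is the Smagorinsky model. In both cases, for every $y_0 \in H$ there is a unique solution with $y(0) = y_0$ such that
\[
y \in C([0,T];H) \cap L^p(0,T;V_p)\quad\text{and}\quad y' \in L^{p'}(0,T;V_p^*)\quad \forall T < \infty;
\]
see \cite[Chapter VI]{DL} and \cite{Lady}, respectively.

Let $\|g\|_* = \sup\{(g,v) : v \in V_2,\ \|\nabla v\|_{L^2} \le 1\}$. Let $K_p$ be the constant in Korn's inequality $\|\nabla v\|^p_{L^p} \le K_p\|Dv\|^p_{L^p}$ on $W_0^{1,p}(\Omega)^n$. We set $q = 1 + \frac n2 \le p$ and
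\[
R = \frac{\|g\|_*}{\nu|\Omega|^{1/2}}\ \text{ in case \eqref{E6.2}},\qquad R = \Big(\frac{pK_p\|g\|_*^2}{2\nu\tau|\Omega|}\Big)^{\frac1p}\ \text{ in case \eqref{E6.3}}.
\]
We shall use the Lieb--Thirring inequality \cite{LT,FLW}. It states that there is a constant $L_n$, depending only on $n$, such that for $\hat\nu > 0$ and $0 \le W \in L^q(\R^n)$ the negative part of the operator $-\hat\nu\Delta - W$ in $L^2(\R^n)$ satisfies
\begin{equation}
\tr(-\hat\nu\Delta - W)_- \le L_n\hat\nu^{-\frac n2}\int_{\R^n}W^q\dx.
\label{E6.4}
\end{equation}

\begin{theorem}
In both cases, \eqref{E6.1} has a global attractor $\cA \subset H$, and
\begin{equation}
\dim\cA \le n2^qL_n|\Omega|\Big(\frac R\nu\Big)^{\frac n2}.
\label{E6.5}
\end{equation}
In particular, for the planar Bingham fluid and every $\tau > 0$,
\begin{equation}
\dim\cA \le 8L_2\frac{|\Omega|^{1/2}\|g\|_*}{\nu^2}.
\label{E6.6}
\end{equation}
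\label{T6.1}
\end{theorem}

\begin{proof}
{\em Step I: Energy estimates.} Taking $v = 0$ in \eqref{E6.1} we obtain
\begin{equation}
\frac{d}{dt}\|y\|^2 + \nu\|\nabla y\|^2_{L^2} + 2j(y) \le \frac{\|g\|_*^2}{\nu}.
\label{E6.7}
\end{equation}
Hence there is a bounded absorbing set. For initial values in a bounded set, \eqref{E6.7} and the definition of $R$ give $\int_0^T\|\nabla y\|_{L^p}^p\dt \le |\Omega|R^pT + C$, with $C$ independent of $T$. Young's inequality $s^q \le R^q\big(1 - \frac qp + \frac qp(s/R)^p\big)$ then leads to
\begin{equation}
\int_0^T\|\nabla y\|_{L^q}^q\dt \le |\Omega|R^qT + C_1\quad \forall T > 0.
\label{E6.8}
\end{equation}

{\em Step II: Differences of solutions.} Let $y$ and $z$ be solutions and $w = y - z$. We test the inequality for each of them with the other one and add. Since $b(y,y,w) - b(z,z,w) = b(w,y,w)$, we get
\begin{equation}
\frac12\frac{d}{dt}\|w\|^2 + \nu\|\nabla w\|^2_{L^2} + c\|\nabla w\|^p_{L^p} \le \int_\Omega|\nabla y||w|^2\dx
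\label{E6.9}
\end{equation}
with $c = 0$. In case \eqref{E6.3} the functional $j$ is differentiable and \eqref{E6.1} is an equation. There the inequality $(|P|^{p-2}P - |Q|^{p-2}Q):(P - Q) \ge 2^{2 - p}|P - Q|^p$ and Korn's inequality give \eqref{E6.9} with some $c > 0$.

By the inequalities of H\"older, Gagliardo--Nirenberg, and Young, for every $h \in L^q(\Omega)$ and $\delta > 0$ we have
\begin{equation}
\int_\Omega|h||w|^2\dx \le C\|h\|_{L^q}\|\nabla w\|_{L^2}^{\frac{2}{q'}}\|w\|^{\frac2q} \le \delta\|\nabla w\|^2_{L^2} + C_\delta\|h\|_{L^q}^q\|w\|^2.
\label{E6.10}
\end{equation}
We insert this in \eqref{E6.9} with $h = |\nabla y|$ and $\delta = \nu/2$. By \eqref{E6.8} and Gronwall's lemma we find in both cases, for initial values in a bounded set,
\begin{equation}
\max_{0 \le t \le T}\|w(t)\|^2 + \int_0^T\|\nabla w\|_{L^p}^p\dt \le C_T\|w(0)\|^2.
\label{E6.11}
\end{equation}
In particular, the solutions define a jointly continuous semigroup on $H$. By \eqref{E6.7}, each trajectory starting in the absorbing set meets a fixed closed ball of $V_2$ at some time in $[0,1]$. Lemma \ref{L3.1} provides a compact, absorbing, positively invariant set $\cB$. From now on, $C_1$ and $C_T$ are the constants corresponding to $\cB$.\vspace{2mm}

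{\em Step III: The weighted inequality.} We fix $\delta \in (0,\nu)$ and set $\hat\nu = \nu - \delta$ and $\sigma = R$. Let $T > 0$, $\bar y_0 \in \cB$, and $\bar y = S(\cdot)\bar y_0$. We define
\[
W(t) = (\sigma + |\nabla\bar y(t)|)\chi_\Omega,\qquad B(t) = \iota^*(-\hat\nu\Delta - W(t))_-\,\iota.
\]
Here $\iota:H \to L^2(\R^n)^n$ is the extension by zero, and the Schr\"odinger operator acts on each component. By the analogue of \eqref{E6.10} in $\R^n$, this operator depends continuously on $W \in L^q(\R^n)$ in the norm resolvent sense, with a locally uniform lower bound. Hence its negative part is norm continuous in $W$, and $B$ is measurable. Since $\iota$ is an isometry, \eqref{E6.4} and \eqref{E6.8} yield
\begin{equation}
\int_0^T\tr B(t)\dt \le nL_n\hat\nu^{-\frac n2}2^{q - 1}\big(2|\Omega|R^qT + C_1\big) = \Theta T + C_2,
\label{E6.12}
\end{equation}
where $\Theta = n2^qL_n\hat\nu^{-n/2}|\Omega|R^q$, and $C_2$ is independent of $T$ and $\bar y_0$.

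Let $y$ and $z$ start in $\cB$ at distance at most $\varepsilon$ from $\bar y_0$. In \eqref{E6.9} we use $|\nabla y| \le |\nabla\bar y| + |\nabla(y - \bar y)|$, and we estimate the second term by \eqref{E6.10}. This gives
\begin{align*}
\frac12\frac{d}{dt}\|w\|^2 + \sigma\|w\|^2 &\le -\int_\Omega\big(\hat\nu|\nabla w|^2 - W|w|^2\big)\dx + C_\delta\|\nabla(y - \bar y)\|_{L^q}^q\|w\|^2\\
&\le (B(t)w,w) + 4C_TC_\delta\varepsilon^2\|\nabla(y - \bar y)\|_{L^q}^q,
\end{align*}
where we used \eqref{E6.11} and $\|w(0)\| \le 2\varepsilon$. Multiplying by $\e^{2\sigma t}$ and integrating we arrive at \eqref{E3.2} with
\[
r_y(t) = 4C_TC_\delta\e^{2\sigma T}\|\nabla(y(t) - \bar y(t))\|_{L^q}^q.
\]
This function does not depend on $z$. We apply \eqref{E6.11} to $y - \bar y$ and use H\"older's inequality to get $\int_0^Tr_y\dt \le C_{T,\delta}\,\varepsilon^{2q/p}$, with a constant independent of $\bar y_0$ and $y$. Thus $\int_0^Tr_y\dt \le 1$ whenever $\varepsilon \le \varepsilon_T$, for some $\varepsilon_T > 0$.\vspace{2mm}

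{\em Step IV: Conclusion.} By Step III, Theorem \ref{T3.2} applies with $C_0 = C_2 + 2$. Therefore
\[
\dim\cA \le \frac{\Theta}{\sigma} = n2^qL_n|\Omega|\Big(\frac{R}{\nu - \delta}\Big)^{\frac n2}.
\]
Letting $\delta \to 0$ we obtain \eqref{E6.5}. For $n = q = 2$ this is \eqref{E6.6}.
\end{proof}

\begin{remark}
In two dimensions $\|g\|_* \le C|\Omega|^{1/2}\|g\|$ with a universal constant. Hence \eqref{E6.6} is linear in the Grashof number $|\Omega|\|g\|/\nu^2$. This is the order of the classical bound for the Navier--Stokes equations with no-slip boundary conditions \cite{Temam,CI}.
\end{remark}

\section{Conclusions}
\label{S7}

Three exponential rates appear in the analysis, and each has its own purpose.\vspace{2mm}

{\em I - Existence of the attractor: the discount factor $\e^{-2\omega t}$.} With $\omega$ as in \eqref{E1.5}, the weighted estimate for differences has no defect. It provides the compactness of the semigroup generated by (P).\vspace{2mm}

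{\em II - Dimension of the attractor: the weight $\e^{2\sigma t}$ with $\sigma > 0$.} The defect of the weighted estimate has trace $\Theta$, and the dimension is at most $\Theta/\sigma$. For (P), the choice $\sigma = \mu_{m+1}$ gives the Lyapunov dimension. For fluids we take for $\sigma$ the bound $R$ on the mean velocity gradient.\vspace{2mm}

{\em III - Exponential attraction: a second rate $\hat\sigma < \sigma$.} Every such rate of attraction is achieved by a compact set of dimension at most $\Theta/\hat\sigma$. In general we have shown the positive invariance of this set only under one map $S(T)$. Invariance for all times is obtained under the time regularity of Remark \ref{R3.1}.\vspace{2mm}

The method requires an energy inequality for differences in a fixed Hilbert norm, with a nondegenerate principal part. It does not cover degenerate diffusions, whose attractors can have infinite dimension \cite{EZ}, and we have not treated the Cahn--Hilliard equation with variable mobility. For fluids we have proved upper bounds only.

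\end{document}
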